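# The homotopy type of spaces of symplectic embeddings of four-dimensional ellipsoids

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $E(a,b)=\{\pi|z_1|^2/a+\pi|z_2|^2/b\le 1\}\subset(\mathbb C^2,\omega_0)$, always with $a\le b$. A *target* $X$ is the interior of a convex toric domain $\{z:(\pi|z_1|^2,\pi|z_2|^2)\in\Omega\}$. Here $\Omega$ is the region under a concave nonincreasing graph, and it meets the two axes in $[0,c]$ and $[0,d]$. Examples are open ellipsoids, open polydiscs, and the open ball $B(R)$ of capacity $R$.

We write $\operatorname{Emb}(E,X)$ for the space of symplectic embeddings with the $C^\infty$ topology, and $\simeq$ for weak homotopy equivalence.

### What was known

* McDuff [Mc] and Cristofaro-Gardiner [CG] characterized when these spaces are nonempty. McDuff also proved connectedness for ellipsoid targets, and [CG] extends this to convex toric targets. For $E(1,x)\to B(R)$, McDuff and Schlenk [MSch] computed the threshold. It is an infinite Fibonacci staircase for $x<(7+3\sqrt5)/2\approx6.85$.
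* Munteanu [Mu] studied the loop that rotates $z_1$ once positively and $z_2$ once negatively. For ellipsoids he proved that it is noncontractible if $a<c<b<d$ and $c<2a$. He asked what happens when $2a<c<b<d$.
* Chaidez and Munteanu [CM] showed, in all dimensions and under similar inequalities, that the torus of rotations injects in mod 2 homology.
* Full homotopy types have been computed for round balls in several targets [ALP, HPW, AKP].

For non-round ellipsoids, the results beyond connectedness exhibit particular nonzero classes. I know of no earlier computation of the homotopy type, or even of the fundamental group, in Munteanu's range. This account of the literature is from memory.

### What is new

The first theorem determines the homotopy type for every nested pair.

**Theorem A.** *Suppose $E(a,b)\subset X$, that is, $a<c$ and $b<d$. Put $k=\lceil c/a\rceil-1$. Then*
$$
\operatorname{Emb}(E(a,b),X)\simeq
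\begin{cases}
U(2)& b<c,\\
T^2& c\le b,\ k=1,\\
S^1\times\big(S^3\vee S^{2k-1}\vee S^{2k}\big)& c\le b,\ k\ge2 .
\end{cases}
$$
*In the second case the torus of rotations gives the equivalence. Munteanu's loop is contractible if and only if $c>\min(2a,b)$.*

This answers Munteanu's Open Question 1.5: the loop is contractible. In that range the space is nevertheless complicated, since its rational homotopy groups grow exponentially. Theorem A also implies his main theorem, by restricting to the inscribed ellipsoid and slightly enlarging the target.

The second theorem treats embeddings that need not come from inclusions. It covers the entire Fibonacci staircase.

**Theorem B.** *Suppose $x\le7$ or $R>x/2$. Put $k=\lceil R\rceil-1$. If $\operatorname{Emb}(E(1,x),B(R))$ is nonempty, its weak homotopy type is as follows.*

| Range | Homotopy type |
|---|---|
| $R>x$ | $U(2)$ |
| $x/2<R\le x$ | $U(2)\times S^{2k-3}$ |
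| $3<R\le x/2$ | $U(2)\times(S^3\vee S^3\vee S^4)$ |
| $R\le\min(3,x/2)$ | $U(2)\times T^2$ |

The third theorem holds for every target, arbitrarily close to a full filling. It is a higher-homotopy version of the packing stability of Biran and Buse–Hind.

**Theorem C.** *Let $r=\min(c,d)$ and $k=\lceil r/a\rceil-1$. Suppose $r>10a/3$ and $\operatorname{vol}E(a,b)<\operatorname{vol}X$. Then the derivative at the origin,*
$$\operatorname{Emb}(E(a,b),X)\to Sp(4,\mathbb R)\simeq U(2),$$
*is bijective on $\pi_i$ for $i<2k-3$ and surjective on $\pi_{2k-3}$. In particular $\pi_1=\mathbb Z$.*

By Theorem B, the number $2k-3$ cannot be improved.

All three results come from Theorem D below, which describes the embedding space by holomorphic curves for arbitrary $a,b$. I do not evaluate that description explicitly outside the ranges above.

**Sources of ideas.** The link between embeddings and positivity on blow-ups is due to McDuff and Polterovich. The use of spaces of almost complex structures follows Gromov, Abreu, McDuff and Lalonde–Pinsonnault, and finite-dimensional models for ball packings appear in [AKP]. Section 3 uses Sullivan's duality [Su] and an analogue of Siu's decomposition of currents. The cubic in Section 6 is familiar from work of Orevkov and McDuff–Siegel.

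## 2. The model

### Standard inputs

A *curve* in a closed almost complex four-manifold is the image of a simple holomorphic map from a closed connected Riemann surface. A *cycle* is a finite sum of curves with positive integer coefficients. We identify homology with cohomology.

We use the following standard facts [MS, W]:

* positivity of intersections, and finiteness of singular points and of intersections of distinct curves;
* the area of a curve in a small ball of radius $r$ centred on it is comparable to $r^2$;
* adjunction: a curve of genus $\gamma$ has $C^2-c_1(C)\ge2\gamma-2$, with equality exactly when it is embedded;
* Gromov compactness, and generic transversality for simple curves in families.

We also use this consequence of Taubes' theorem and the wall-crossing formula [T, LL]; see also [Z, §2].

**(SW)** *Let $(Y,\omega)$ be a closed symplectic four-manifold with $b^+=1$ and $b_1=0$, and let $J$ be $\omega$-tame. Every integral class $A$ with $A^2+c_1\cdot A\ge0$ and $(A+c_1)\cdot[\omega]>0$ is represented by a $J$-cycle.*

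We normalize $d^ch=-\frac1{2\pi}dh\circ J$. Then $\omega_0=dd^ch_0$ for $h_0=\pi|z|^2/2$. The notation $\lambda X$ means that areas are scaled by $\lambda$.

### Polygonal targets

Call $X$ *polygonal* if $\Omega$ is a Delzant polygon. Then $X=M\setminus D$, where $(M,\omega,J_0)$ is a toric Kähler surface and $D=\bigcup D_i$ corresponds to the edges not on the axes. Let $n_i=(n_{i1},n_{i2})\in\mathbb Z_{\ge0}^2$ be the primitive outward normals of these edges.

The complex manifold $(X,J_0)$ is $\mathbb C^2$, with coordinates $\zeta_j$ having poles of order $n_{ij}$ along $D_i$. Moreover
$$[\omega]=\sum_i\lambda_i[D_i],\qquad \lambda_i=\max_{\mu\in\Omega}n_i\cdot\mu>0, \tag{1}$$
and $\omega|_X=dd^ch$ with $h\to+\infty$ at $D$.

Every target is an increasing union of polygonal ones: approximate $\Omega$ from inside by polygons with rational normals, and cut corners. We may require that $(1,0)$ and $(1,1)$ occur among the normals.

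### Statement of the model

Let $X$ be polygonal. Let $\widehat{\mathcal J}$ be the set of $\omega$-tame almost complex structures on $M$ that equal $J_0$ near $D$. A *chart* for $J$ is a germ of $J$-holomorphic open embedding $\psi:(\mathbb C^2,0)\to X$. If a cycle $C$ has local equation $\sum f_{ij}z_1^iz_2^j$ in this chart, put
$$v(C)=\min\{bi+aj:f_{ij}\ne0\}.$$
This is additive in $C$. Let $\Gamma=\psi(\{z_1=0\})$, and call the local intersection number $(C\cdot\Gamma)_0$ the *contact* of $C$. If $C$ is smooth at $\psi(0)$, then
$$v(C)=\min\big(b,\ a\,(C\cdot\Gamma)_0\big). \tag{2}$$

Call $(J,\psi)$ **unobstructed** if there is $\lambda>1$ such that $\omega(C)\ge\lambda v(C)$ for all $J$-curves $C$.

Let $\mathcal J\subset\widehat{\mathcal J}$ consist of the structures that also equal $J_0$ near $0$, with the direct limit topology over neighbourhoods of $D\cup\{0\}$. The Cayley transform identifies both $\mathcal J$ and $\widehat{\mathcal J}$ with convex sets.

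Fix $N\ge\max(7,b/a)$. Let $G\simeq U(2)$ be the group of $N$-jets of biholomorphisms of $(\mathbb C^2,0)$. We represent its elements by polynomial maps of degree at most $N$, which are charts for every $J\in\mathcal J$. Set
$$\mathcal U=\mathcal U(a,b)=\{(J,g)\in\mathcal J\times G\ \text{ unobstructed}\}.$$

**Theorem D.** *For every polygonal $X$ and all $a\le b$, the set $\mathcal U$ is open and*
$$\operatorname{Emb}(E(a,b),X)\simeq\mathcal U.$$
*The equivalence respects precomposition by $T^2$ and restriction to smaller ellipsoids. It identifies the derivative map with the projection $\mathcal U\to G$.*

### Blow-ups

A structure with a chart is integrable near $\psi(0)$. So we can blow up this point and points infinitely near it. Let $\varpi:\widetilde M\to M$ be such a blow-up. Its curves are the exceptional curves and the strict transforms $\widetilde C$.

At each blow-up, add a small multiple of $dd^c(\text{cutoff}\cdot\log|z|)$ to the form. This produces a function $\phi_0$, supported near the exceptional set, with logarithmic poles along an arbitrarily small effective real exceptional divisor $Z_0$. It has two properties:

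* $\widetilde\omega=\varpi^*\omega+dd^c\phi_0$ extends to a taming form in the class $\varpi^*[\omega]-Z_0$;
* $dd^c(h_0+\phi_0)$ extends to a Kähler form near the exceptional set.

Since $c_1(M)\cdot[\omega]>0$, (SW) gives:

**(SW′)** *Every integral class $A$ on $\widetilde M$ with $A^2+c_1\cdot A\ge0$ and $A\cdot\varpi^*[\omega]\ge0$ is represented by a cycle.*

Let $(a',b')=\rho\,(p,q)$ with $p\le q$ coprime positive integers, and let $v'$ be the corresponding valuation. Let $\widetilde M(a',b')$ be the minimal blow-up resolving the pencil $[z_1^p:z_2^q]$. Let $Z$ be the fixed divisor of the pulled-back pencil, and put
$$\alpha=\varpi^*[\omega]-\rho Z.$$

The function $u'=\frac\rho2\log(|z_1|^{2p}+|z_2|^{2q})$ has logarithmic poles along $\rho Z$, and $dd^cu'$ extends to a smooth semipositive form. Hence $\alpha$ is nonnegative on exceptional curves.

The number $Z\cdot\widetilde C$ is the local intersection number of $C$ with a generic member $t\mapsto(\text{const}\cdot t^q,t^p)$ of the pencil. Also $Z^2=-pq$. Therefore
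$$\alpha\cdot\widetilde C=\omega(C)-v'(C),\qquad \alpha^2=[\omega]^2-a'b'. \tag{3}$$

Call such a pair $(a',b')$ an *enlargement* if $a'>a$ and $b'>b$. Then $(J,\psi)$ is unobstructed exactly when, for some enlargement, $\alpha$ is nonnegative on all curves.

## 3. Curves and taming forms

We need a Kleiman criterion valid for every tame $J$, with no genericity assumption. Related results were obtained by inflation; see [Z]. The following proof handles singular curves directly.

**Theorem 3.1.** *Let $(Y,\omega,J)$ be as in (SW). If $\alpha\in H^2(Y;\mathbb R)$ is nonnegative on all $J$-curves, then for every $\eta>0$ the class $\alpha+\eta[\omega]$ contains a symplectic form taming $J$.*

Fix a Hermitian metric. For a complex tangent line $\xi$ and a two-form $\beta$, write $\beta(\xi)=\beta(e,Je)$, where $e\in\xi$ is a unit vector. A *positive current* is a functional
$$T(\beta)=\int\beta(\xi)\,d\mu(\xi),$$
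where $\mu$ is a finite positive measure on the compact bundle of complex tangent lines. It is *closed* if it vanishes on exact forms. For $S\subset Y$, let $\mu(S)$ be the mass above $S$, and let $1_ST$ be the corresponding part of $T$.

**Lemma 3.2.** *Let $T$ be closed and positive, and let $C$ be a curve.*

1. *Points have zero mass.*
2. *If $\mu(C)=0$, then $[T]\cdot[C]\ge0$.*
3. *$1_CT$ is a nonnegative multiple of the current of integration over $C$.*

*Proof.* (1) Near the given point choose a primitive $\beta$ of $\omega$ that vanishes at the point. Let $\chi_r$ be a cutoff at scale $r$, equal to $1$ near the point. Then $T(\chi_r\omega)=-T(d\chi_r\wedge\beta)$. The form on the right is uniformly bounded and supported in a punctured ball of radius $r$. The mass of this punctured ball tends to zero, which proves (1).

(2) We mollify $C$. Choose vector fields $V_1,\dots,V_n$ spanning every tangent space, and let $\Phi_w$ be the time-one flow of $\sum w_iV_i$. Let $\rho_\epsilon$ be a standard mollifier on $\mathbb R^n$, positive near $0$. Define $\tau_\epsilon$ by
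$$\int_Y\tau_\epsilon\wedge\beta=\int\Big(\int_C\Phi_w^*\beta\Big)\rho_\epsilon(w)\,dw.$$
For small $w$ the maps $w\mapsto\Phi_w(x)$ are submersions. So $\tau_\epsilon$ is a smooth closed form, dual to $C$, and supported within $O(\epsilon)$ of $C$.

Below, $K$ denotes large constants independent of $\epsilon$. For a complex line $\xi\subset T_yY$, the coarea formula gives
$$\tau_\epsilon(\xi)=\int\det A_{x,w}\;d\nu_y(x,w),\qquad A_{x,w}=\operatorname{pr}_{\xi^\perp}\circ\, d\Phi_w|_{T_xC}.$$
Here $\nu_y$ is a positive measure on $\{(x,w):x\in C,\ |w|\le\epsilon,\ \Phi_w(x)=y\}$.

The pushforward of $\rho_\epsilon\,dw$ under $w\mapsto\Phi_w(x)$ has density $O(\epsilon^{-4})$ and is supported within $O(\epsilon)$ of $x$. Its density is comparable to $\epsilon^{-4}$ on a ball about $x$ of radius comparable to $\epsilon$. By the quadratic area bounds for $C$, the mass of $\nu_y$ is therefore at most $K\epsilon^{-2}$. It is at least $\epsilon^{-2}/K$ when $\operatorname{dist}(y,C)\le\epsilon/K$.

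The antilinear part $A''$ of $A=A_{x,w}$ is $O(\epsilon)$, because $d\Phi_w$ commutes with $J$ up to $O(|w|)$. The key point is that this error enters the determinant quadratically. With $A'$ the complex linear part,
$$\det A=|A'|^2-|A''|^2\ge\tfrac12\|A\|^2-K\epsilon^2. \tag{4}$$
Consequently $\tau_\epsilon(\xi)\ge-K$ everywhere. Thus
$$[T]\cdot[C]=T(\tau_\epsilon)\ge-K\mu(\operatorname{supp}\tau_\epsilon),$$
and letting $\epsilon\to0$ proves (2).

(3) Near a smooth point write $C=\{f=0\}$, with $f$ a submersion to $\mathbb R^2$, and work in a slightly smaller neighbourhood. On the plane $d\Phi_w(T_xC)$ we have $df=O(\epsilon)$. The distance from this plane to $\xi$, as unoriented planes, is comparable to $\|A\|$. Hence $\|df|_\xi\|\le K(\|A\|+\epsilon)$. By (4),
$$\tau_\epsilon(\xi)\ge \frac{\|df|_\xi\|^2}{K\epsilon^2}-K\qquad\text{where }|f|\le\epsilon/K.$$
Since $T(\tau_\epsilon)$ is constant and $\tau_\epsilon\ge-K$ everywhere, it follows that
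$$\int_{|f|\le r}\|df|_\xi\|^2\,d\mu\le Kr^2. \tag{5}$$
In particular, $\xi=TC$ almost everywhere above the smooth part of $C$.

Let $\beta$ be a one-form supported in this neighbourhood. Let $\chi_r=\chi(|f|/r)$, where $\chi$ equals $1$ near $0$ and vanishes on $[1,\infty)$. By Cauchy–Schwarz and (5),
$$|T(\chi_r\,d\beta)|=|T(d\chi_r\wedge\beta)|\le K\,\mu(0<|f|\le r)^{1/2}\longrightarrow0.$$
So $1_CT$ is a closed current of top dimension on the smooth part of $C$, which is connected. It is therefore a constant multiple of integration there. By (1), the singular points contribute nothing. ∎

*Proof of Theorem 3.1.* Let $\mathcal P=\{A:A^2>0,\ A\cdot[\omega]>0\}$. By (SW), every rational class in $\mathcal P$ has a multiple represented by a cycle. Since $b^+=1$, the cone $\overline{\mathcal P}$ is self-dual. Hence any class that is nonnegative on all curves lies in $\overline{\mathcal P}$.

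Let $T$ be closed and positive. Distinct curves meet in finite sets, which have no mass, so only countably many curves carry mass. By Lemma 3.2(3),
$$T=\sum m_iC_i+T',\qquad m_i\ge0,$$
where the sum converges in mass and $T'$ is closed, positive, and has no mass on any curve. By Lemma 3.2(2), $[T']\in\overline{\mathcal P}$. Also $\alpha\in\overline{\mathcal P}$. Hence $\alpha\cdot[T]\ge0$, and $(\alpha+\eta[\omega])\cdot[T]>0$ whenever $\mu\neq0$.

The closed forms in the class $\alpha+\eta[\omega]$ define an affine space of continuous functions of $\xi$. Suppose it misses the open cone of positive functions. Hahn–Banach then gives a nonzero positive measure that is nonpositive on this affine space. Its current is closed and has $(\alpha+\eta[\omega])\cdot[T]\le0$, a contradiction. ∎

## 4. Proof of Theorem D

Write $E=E(a,b)$ and
$$H=\frac{\pi|z_1|^2}a+\frac{\pi|z_2|^2}b,\qquad \delta_t(z)=(e^{t/a}z_1,e^{t/b}z_2),\qquad u=\max(a\log|z_1|,\,b\log|z_2|).$$
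Thus $u\circ\delta_t=u+t$.

### Two local constructions

**Lemma 4.1.** *Let $\chi:[0,\Lambda)\to\mathbb R$ be smooth and nondecreasing. Then $\Theta_\chi(z)=\delta_{\chi(H(z))}(z)$ embeds $\{H<\Lambda\}$ in $\mathbb C^2$. The form $(\Theta_\chi)_*\omega_0$ is Kähler and equals $dd^cw$, where*
$$w\circ\Theta_\chi=h_0+\int_0^H s\chi'(s)\,ds.$$

*Proof.* On each nonconstant orbit of $\delta$, the map is $t\mapsto t+\chi(H(\delta_tz))$, whose derivative is at least $1$. The differential at the origin is invertible. So $\Theta_\chi$ is an embedding.

Put $\mu_j=\pi|z_j|^2$ and $n=(1/a,1/b)$. The map preserves the angles $\theta_j$. The logarithmic radii of the image point are $l_j=\frac12\log(\mu_j/\pi)+\chi(H)n_j$. Hence $dw=\sum\mu_j\,dl_j$, and so $dd^cw=\frac1{2\pi}\sum d\mu_j\wedge d\theta_j$.

The matrix $\partial l/\partial\mu=\operatorname{diag}(1/2\mu_j)+\chi'nn^T$ is positive definite. So the form is Kähler off the axes. By continuity and nondegeneracy it is Kähler everywhere. ∎

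**Lemma 4.2.** *Let $\kappa=dd^ch$ be Kähler and let $\sigma=\kappa+d\beta$. Suppose that, in the metric of $\kappa$, we have $|\beta|\le B$ and $\sigma(\xi)\ge m>0$ for all complex lines $\xi$. Let $\epsilon>0$, and let $[h_1,h_2]$ be a sufficiently long interval. Then there is a closed taming form equal to $\sigma$ on a prescribed one of the sets $\{h\le h_1\}$, $\{h\ge h_2\}$, and equal to $\theta_0\kappa$ on the other, where $\theta_0$ is a constant with $|\theta_0-1|\le\epsilon$.*

*Proof.* We may assume $m\le1$ and $\epsilon<m/2$. Fix $K>\pi B^2/m$. Let $\chi$ pass from $1$ on the prescribed side to $0$ on the other, with $|\chi'|\le2/(h_2-h_1)$. Let $\theta$ equal $1$ on the prescribed side and satisfy $\theta'=K\chi'^2$. For a long interval, $|\theta-1|\le\epsilon$. Consider
$$d\big(\theta(h)d^ch+\chi(h)\beta\big)=(\theta-1)\kappa+\big((1-\chi)\kappa+\chi\sigma\big)+\theta'dh\wedge d^ch+\chi'dh\wedge\beta.$$
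Put $y=|\chi'|\,\|dh|_\xi\|$. The value of this form on $\xi$ is at least
$$-\epsilon+m+\frac{Ky^2}{2\pi}-By\ \ge\ m-\epsilon-\frac{\pi B^2}{2K}>0.\qquad∎$$

### Adapted forms

A closed form $\sigma$ on $M$ is *$t$-adapted* to $(J,\psi)$ if it tames $J$, equals $\omega$ near $D$, and $\psi\circ\delta_{-t}$ is a holomorphic symplectic embedding of a neighbourhood of $E$ into $(X,J,\sigma)$. Here we use a representative of the germ $\psi$. Since $H^2_c(X)=0$, an adapted form is cohomologous to $\omega$. Adapted forms have three properties.

**(a) Convexity.** For fixed $t$, they form a convex set.

**(b) Shrinking.** Suppose $\varphi=\psi\delta_{-t}$ is symplectic on $\{H<\Lambda\}$. Choose $1<\lambda<\Lambda$, and a nondecreasing $\chi$ equal to $-1$ on $[0,\lambda]$ and to $0$ near $\Lambda$. On the image of $\varphi$, replace $\sigma$ by $(\varphi\Theta_{\tau\chi})_*\omega_0$. By Lemma 4.1 this gives a smooth path of $(t+\tau)$-adapted forms, $\tau\ge0$, starting at $\sigma$. The corresponding embeddings are all symplectic on $\lambda E$. This construction works in compact families.

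**(c) Stability.** If $(J,\psi)$ varies slightly, with $\psi$ defined on a fixed neighbourhood of $\delta_{-t}E$, extend the variation of $\psi$ to a small compactly supported isotopy of $X$. Pushing $\sigma$ forward gives $t$-adapted forms for the nearby pairs, because taming is an open condition.

**Proposition 4.3.** *A pair $(J,\psi)$ is unobstructed if and only if it has an adapted form.*

*Proof.* Suppose it has an adapted form, and let $f$ be the local equation of a curve $C$. By (b), there is $\lambda>1$, independent of $C$, such that for all large $t$
$$\omega(C)\ge\operatorname{area}_{\omega_0}\big(\{f\circ\delta_{-t}=0\}\cap\lambda E\big).$$
The functions $e^{tv(C)/ab}f\circ\delta_{-t}$ converge locally uniformly to the lowest weight part $f_0$ of $f$. So their divisors converge as currents.

The polynomial $f_0$ is a product of factors $z_1$, $z_2$ and, if $pb=qa$ with $p,q$ coprime, $z_1^p-\text{const}\cdot z_2^q$. Their zero sets have areas $\lambda b$, $\lambda a$ and $\lambda pb$ in the interior of $\lambda E$. Thus $\omega(C)\ge\lambda v(C)$.

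Conversely, suppose that $(J,\psi)$ is unobstructed.

*Step 1: a form with a pole.* Choose an enlargement for which $\alpha$ is nonnegative on all curves. Theorem 3.1 gives a taming form $\widetilde\sigma$ on $\widetilde M(a',b')$ in the class $\alpha+\eta[\widetilde\omega]$, with $\eta$ small.

Near $D$, this form is cohomologous to $(1+\eta)\omega$, whose potential tends to $+\infty$ at $D$. Near the exceptional set, it is cohomologous to the Kähler form extending $dd^c\phi$, where
$$\phi=u'+\eta(h_0+\phi_0)\le u'+O(1).$$
This potential tends to $-\infty$ at the exceptional set. In both places the bounds required by Lemma 4.2 hold by compactness.

Apply that lemma at both ends and rescale. We obtain a closed taming form $\sigma$ on $M\setminus\{\psi(0)\}$ that equals $\omega$ near $D$ and $dd^c(\theta_0\phi)$ near $\psi(0)$. The constant $\theta_0$ can be made arbitrarily close to $1$. Since $a'>a$ and $b'>b$, we can arrange that, on a small punctured ball in the chart,
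$$\phi_1:=\theta_0\phi\le\lambda u+O(1)\qquad\text{for some }\lambda>1.$$

*Step 2: inserting the ellipsoid.* Choose $1<\Lambda<\lambda$. Apply Lemma 4.1 with $\chi=0$ near $[0,1]$ and $\chi(s)=-\log(\Lambda-s)$ near $\Lambda$. Then $\Theta_\chi$ maps onto $\mathbb C^2$. The function $w$ is smooth, strictly plurisubharmonic, and equal to $h_0$ near $E$.

Integration by parts gives $w\circ\Theta_\chi=\Lambda\chi(H)+O(1)$. Also $\max(u,0)\circ\Theta_\chi=\chi(H)+O(1)$. So, uniformly in $t$,
$$w_t:=w\circ\delta_t-\Lambda t=\Lambda\max(u,-t)+O(1).$$
Choose $K$ so that $w_t-K<\phi_1-1$ near the boundary of the small ball, for all large $t$. On $\delta_{-t}(2E)$ we have
$$w_t-K\ge-\Lambda t-O(1),\qquad \phi_1\le-\lambda t+O(1).$$
For large $t$, the regularized maximum of $\phi_1$ and $w_t-K$ therefore equals $\phi_1$ near the boundary and $w_t-K$ near $\delta_{-t}E$. It is smooth and strictly plurisubharmonic. Its $dd^c$, extended by $\sigma$, is $t$-adapted. ∎

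Together with (c), this proves that $\mathcal U$ is open.

### The equivalence

Let $\widehat{\mathcal U}$ consist of the unobstructed pairs $(J,\psi)$ for which $J\in\widehat{\mathcal J}$ is $\omega$-compatible at $\psi(0)$. Let $\mathcal E$ consist of the pairs $(J,\varphi)$, where $J\in\widehat{\mathcal J}$ and $\varphi$ is a germ along $E$ of a $J$-holomorphic symplectic embedding into $(X,\omega)$. By Proposition 4.3 there are maps
$$\operatorname{Emb}(E,X)\longleftarrow\mathcal E\longrightarrow\widehat{\mathcal U}\longleftarrow\mathcal U. \tag{6}$$

We work with smooth families, in which all the neighbourhoods involved are locally uniform in the parameter. Formally, each space is replaced by its smooth singular complex. For the two outer spaces, smooth approximation shows that this gives the usual weak homotopy type. For each arrow we must show that a family over a disc $D^n$, lifted near $\partial D^n$, can be lifted after a homotopy of such data.

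*First arrow.* Extend a family of embeddings smoothly to a neighbourhood of $E$. The error $\varphi^*\omega-\omega_0$ and its radial primitive vanish on $E$. So Moser's argument makes the extension symplectic without changing it on $E$. Then extend $\varphi_*i$ to an element of $\widehat{\mathcal J}$ by convexity. Both steps can be done relative to the given lift.

*Second arrow.* Let $(J_s,\psi_s)$ be a family in $\widehat{\mathcal U}$, lifted on a collar of $\partial D^n$. On the collar, $\omega$ is $0$-adapted, and (b) provides $t$-adapted forms for all $t\ge0$. By Proposition 4.3, (c) and (b), the rest of the disc has a finite open cover carrying smooth families of $t_0$-adapted forms, for one large $t_0$.

Choose a function $t(s)\geq 0$ that vanishes near $\partial D^n$ and equals $t_0$ outside a thinner collar. By (a), a partition of unity gives $t(s)$-adapted forms $\sigma_s$, with $\sigma_s=\omega$ near $\partial D^n$.

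The forms $(1-\tau)\omega+\tau\sigma_s$ all tame $J_s$. Since $H^2_c(X)=0$, Moser's argument gives compactly supported isotopies $f_{s,\tau}$ of $X$ that pull these forms back to $\omega$ and are trivial for $s$ near $\partial D^n$. Consider
$$\big(f_{s,\tau}^*J_s,\ \ f_{s,\tau}^{-1}\circ\psi_s\circ\delta_{-\tau t(s)}\big),\qquad0\le\tau\le1.$$
Areas of curves are homological, and $v$ is invariant under $\delta$, so these pairs are unobstructed. Compatibility at the centre holds because both $\omega$ and $\sigma_s$ are compatible with $J_s$ there. At $\tau=1$ the family lifts to $\mathcal E$.

*Third arrow.* The space of pairs consisting of a point of $X$ and a compatible complex structure at that point is contractible. Homotopies in it are induced by cut-off Hamiltonians of degree at most two. So, relative to the boundary, we can arrange that $\psi_s(0)=0$ and $J_s(0)=J_0(0)$.

In the coordinates $\zeta$, the map $A_s=d\psi_s(0)$ is now complex linear. With a cutoff $\chi$ equal to $1$ near $0$, put
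$$f_{s,\tau}(\zeta)=\zeta+\tau\chi(|\zeta|/r)\big(A_s\psi_s^{-1}(\zeta)-\zeta\big).$$
These maps are $O(r)$-close to the identity in $C^1$. For small $r$, pushing forward by them therefore gives a homotopy in $\widehat{\mathcal U}$. The charts become $(1-\tau)\psi_s+\tau A_s$. So pairs in $\mathcal U$ remain in $\mathcal U$, and at $\tau=1$ every pair is in $\mathcal U$.

The maps (6) visibly respect rotations and restriction. Finally, the derivative at $0$ maps all four spaces to
$$\{A\in GL_4(\mathbb R):A_*i\text{ is compatible with }\omega_0\}.$$
This is a $GL_2(\mathbb C)$-bundle over a contractible space, and the inclusions of a fibre and of $Sp(4,\mathbb R)$ are homotopy equivalences. This proves Theorem D. ∎

### Reduction to finite dimensions

For a smooth family $(J_s)_{s\in P}$ in $\mathcal J$, let $\mathcal U_P=\{(s,g):(J_s,g)\in\mathcal U\}$, with fibres $\mathcal U_s$. Let $\mathcal U_{J_0}\subset G$ be the fibre over $J_0$.

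**Lemma 4.4.** *Suppose $\mathcal U_s\to\mathcal U_P$ is a weak equivalence whenever $P$ is a disc and $s\in P$. Then $\mathcal U_{J_0}\to\mathcal U$ is a weak equivalence.*

*Proof.* Take a map $(D^n,\partial D^n)\to(\mathcal U,\mathcal U_{J_0})$. After smoothing, its $\mathcal J$-component is a smooth sphere based at $J_0$. By convexity this sphere extends over a disc $P$. The map then factors through $(\mathcal U_P,\mathcal U_s)$, so it is trivial in relative homotopy. For $n=0$, use a path to $J_0$. ∎

## 5. Proof of Theorem A

First let $X$ be polygonal, with $(1,0)$ among its normals. Let $S\subset D$ be the corresponding sphere, and let $F$ be the closure of $\{\zeta_2=0\}$. Then
$$[F]=\sum n_{i2}[D_i],\qquad F^2=0,\qquad c_1(F)=2,\qquad\omega(F)=c.$$
We have $n_{i2}>0$ for every $D_i\ne S$. For every $J\in\mathcal J$, the class $F$ is nonnegative on the $D_i$, and by the first formula it is nonnegative on all other curves.

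**The fibre through the origin.** Apply (SW′) to $F-e$ on the one-point blow-up, where $e$ is the exceptional class. This gives a cycle in the class $F$ through $0$.

Every component of any such cycle has zero intersection with $F$. A component through $0$ therefore meets $D$ only in $S$. By (1), its area is a positive integer multiple of $c$, so it is the whole cycle. By adjunction it is an embedded sphere $F_J$. It is unique because $F^2=0$. By Gromov compactness it depends continuously on $J$ in the $C^\infty$ sense.

**No other curve obstructs.** Since $(0,d)\in\Omega$, we have $\lambda_i\ge d\,n_{i2}$. So any curve $C\neq F_J$ through $0$ satisfies
$$\omega(C)\ge d\,(F\cdot C)\ge d\operatorname{mult}_0C\ge\frac db\,v(C).$$
As $d>b$, formula (2) gives
$$\mathcal U=\{(J,g):\min\big(b,\ a\,(F_J\cdot\Gamma)_0\big)<c\}. \tag{7}$$
If $b<c$, this is all of $\mathcal J\times G\simeq U(2)$.

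**The case $c\le b$.** Condition (7) now says that $(F_J\cdot\Gamma)_0\le k$. The group $G$ acts transitively on $N$-jets of smooth curve germs. So over a disc $P$ we can choose $g_s\in G$ continuously, carrying the jet of $F$ to that of $F_{J_s}$. Multiplication by $g_s$ trivializes $\mathcal U_P$, and Lemma 4.4 applies.

Write
$$g(0,t)=(y_0t+\cdots,\ \ y_1t+y_2t^2+\cdots).$$
Then $\mathcal U_{J_0}$ is defined by $(y_1,\dots,y_k)\ne0$. An invertible matrix is specified by its nonzero second column, its determinant, and one free complex parameter. Discarding contractible factors, we get $\mathcal U_{J_0}\simeq S^1\times V$, where $S^1$ records $\det dg(0)$ and
$$V=\{y\in\mathbb C^{k+1}:(y_0,y_1)\ne0,\ (y_1,\dots,y_k)\ne0\}.$$

If $k=1$, then $V=\{y_1\ne0\}\simeq S^1$. If $k\ge2$, cover $V$ by the open sets $\{y_1\ne0\}$ and $\{y_0\ne0,\ (y_2,\dots,y_k)\ne0\}$. This exhibits $V$ as a join:
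$$V\simeq S^1*(S^1\times S^{2k-3})\simeq\Sigma^2(S^1\times S^{2k-3})\simeq S^3\vee S^{2k-1}\vee S^{2k}.$$

**The rotations.** All these spaces are connected, so all orbit maps of $T^2$ are homotopic. On the orbit of the identity, $(\det,y_1)=(t_1t_2,t_2)$. In the second case of the theorem, the orbit map is thus an equivalence. In the other two cases the determinant identifies $\pi_1$ with $\mathbb Z$, so Munteanu's loop, which has class $(1,-1)$, is contractible.

**General targets.** Choose $\lambda>1$ so that decreasing $c$ and $d$ by factors of at most $\lambda^2$ preserves the hypotheses, the case of the theorem, and $k$. Exhaust $X$ by polygonal targets $X_n\supset\lambda^{-1}X$ of the kind just treated.

For each $X_n$, (7) gives $\mathcal U(\lambda a,\lambda b)=\mathcal U(a,b)$. So restriction $\operatorname{Emb}(\lambda E,X_n)\to\operatorname{Emb}(E,X_n)$ is a weak equivalence. After rescaling, this map is homotopic to the inclusion
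$$\operatorname{Emb}(E,\lambda^{-1}X_n)\to\operatorname{Emb}(E,X_n),$$
through $\varphi\mapsto t\varphi(\cdot/t)$ for $1\le t\le\sqrt\lambda$. Now consider
$$\lambda^{-1}X_n\subset\lambda^{-1}X_{n+1}\subset X_n\subset X_{n+1}.$$
Both composites of two consecutive inclusions induce weak equivalences of embedding spaces. Hence all three inclusions do. Every compact family of embeddings into $X$ lies in some $X_n$, so the theorem follows. ∎

## 6. Proof of Theorem B

Here $M=\mathbb{CP}^2$, and the line class $L$ has area $R$. Curves of degree one and two are embedded spheres by adjunction. We call them lines and conics. Put
$$v_s(C)=\min\{si+j:f_{ij}\neq0\}.$$
This is concave in $s$ and is at most the contact of $C$.

The surface $\widetilde M(1,7)$ is obtained by seven successive blow-ups along $\Gamma$. Let $e_i$ be the total exceptional classes. The $i$-th exceptional curve has valuation $v_i$, and it occurs once in each of $e_1,\dots,e_i$. Thus a cycle in the class $nL-\sum m_ie_i$ projects to a cycle of degree $n$ with
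$$v_i\ge m_1+\dots+m_i,$$
and equality holds for a strict transform.

Apply (SW′) to the classes
$$L-e_1-e_2,\qquad 2L-e_1-\dots-e_5,\qquad 3L-2e_1-e_2-\dots-e_7.$$
For every $(J,g)$ we obtain a line tangent to $\Gamma$, a cycle of degree two and contact at least five, and a cycle $Q$ of degree three. By concavity, $Q$ satisfies
$$v_s(Q)\ge s+1\qquad(1\le s\le7). \tag{8}$$
The tangent line is unique by positivity of intersections, and it varies continuously by compactness.

**Lemma 6.1.** *Under the hypotheses of Theorem B, including nonemptiness, $(J,g)$ is unobstructed if and only if $\omega(C)>v_x(C)$ for all lines and conics.*

*Proof.* Necessity is clear.

Suppose $x>7$, so that $R>x/2$. Intersecting any other curve $C$ with the tangent line gives
$$\deg C\ge v_2(C)\ge 2v_x(C)/x.$$
Hence $\omega(C)\ge(2R/x)v_x(C)$, which proves sufficiency in this case.

Now let $x\le7$. By (2), $v_x$ takes finitely many values on lines and conics. So we can choose an enlargement with $x'=b'/a'\le7$ such that their inequalities persist and $E(a',b')$ still embeds. By Theorem D there is a pair $(J^*,g^*)\in\mathcal U(a',b')$. We must show that $\omega(C)\ge v'(C)$ for every $J$-curve $C$ through $0$ of degree at least three.

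*Case 1: $C$ is not a component of $Q$.* The exceptional curves $E_\nu$ of $\widetilde M(a',b')$ have monomial valuations with coprime weights $(q_\nu,p_\nu)$ on $(z_1,z_2)$. By the Euclidean algorithm, $1\le q_\nu/p_\nu\le\lceil x'\rceil\le7$. By (8), $Q$ vanishes to order at least $p_\nu+q_\nu$ along $E_\nu$. Therefore
$$c_1(\widetilde M)=3L-\sum(p_\nu+q_\nu-1)E_\nu=\widetilde Q+\sum r_\nu E_\nu,\qquad r_\nu\ge1.$$
Since $\widetilde C$ meets some $E_\nu$, we have $c_1(\widetilde C)\ge1$. Adjunction then gives
$$\widetilde C^2+c_1(\widetilde C)\ge2c_1(\widetilde C)-2\ge0.$$

Use the basis $L,E_\nu$ to identify the homology of this blow-up with that of the blow-up for $(J^*,g^*)$. This preserves the intersection form, $c_1$ and $\alpha$. By (SW′), the class of $\widetilde C$ is represented by a cycle on the second blow-up, where $\alpha$ is nonnegative on all curves. Hence $\alpha\cdot\widetilde C\ge0$, as required.

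*Case 2: $C=Q$.* Adjunction on $\widetilde M(1,7)$ shows that the multiplicities of $C$ satisfy $\sum m_i(m_i-1)\le2$. So $v_2(Q)\le3$. The concave nonnegative function $v_s(Q)-s-1$ on $[1,7]$ thus vanishes at an interior point, and so it vanishes identically.

Let $Q^*$ be the cubic cycle for $(J^*,g^*)$. Then
$$v'(Q)=a'(x'+1)\le v'(Q^*)\le3R=\omega(Q).\qquad∎$$

### Coordinates on jets

Given $g\in G$, apply Gram–Schmidt to $dg(0)$, starting with the second column, to get $A\in U(2)$. Then $A^{-1}\Gamma$ is a graph $\zeta_1=\sum_{j\ge2}\gamma_j\zeta_2^j$. The map
$$G\to U(2)\times\mathbb C^{N-1},\qquad g\mapsto(A,\gamma_2,\dots,\gamma_N),$$
is a fibre bundle with contractible fibres.

Fix a family $(J_s)$ over a disc $P$. Subtract from $\gamma_j$ the corresponding coefficient of the tangent $J_s$-line, and call the result $y_j$. This is a continuous change of coordinates over $P\times U(2)$. In each case below, Lemma 6.1 and (2) show that $\mathcal U_P$ is the preimage of an explicit subset
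$$V_P\subset P\times U(2)\times\mathbb C^{N-1}.$$

**The case $R>x$.** There is no condition, and we obtain $U(2)$.

**The case $x/2<R\le x$.** Conics impose no condition. The tangent line must have contact at most $k$, that is, $(y_2,\dots,y_k)\ne0$. So $V_P$ is a product, and Lemma 4.4 gives $U(2)\times S^{2k-3}$.

### Osculating conics

Now assume $2R\le x\le7$. In addition to $(y_2,\dots,y_k)\ne0$, every conic must have contact less than $2R$.

If $y_2=0$, every conic has contact at most two. Otherwise it would meet the tangent line with multiplicity at least three.

If $y_2\ne0$, a sum of two lines has contact at most four. So the degree two cycle of contact at least five is a conic. It is unique, since two distinct conics have intersection number four. Contact is upper semicontinuous under convergence of cycles, so Gromov compactness shows that this conic varies continuously. Its coefficients of orders five and six, in the coordinates $y$, are thus continuous functions
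$$F_5,\ F_6\quad\text{of }(s,A,y_2,y_3,y_4),\qquad y_2\ne0.$$

If $R\le5/2$, either the tangent line or this conic obstructs, and the space is empty. Two cases remain.

**The case $5/2<R\le3$.** The conditions are $y_2\ne0$ and $y_5-F_5\ne0$. Again $V_P$ is a product, and we obtain $U(2)\times T^2$.

**The case $3<R\le7/2$.** Here $V_P=Y_P\setminus W_P$, where
$$Y_P=\{(y_2,y_3)\ne0\},\qquad W_P=\{y_2\ne0,\ y_5=F_5,\ y_6=F_6\}.$$
The set $W_P$ is closed in $Y_P$. Indeed, a limit point carries a degree two cycle of contact at least seven, whereas on $Y_P$ a sum of two lines has contact at most six.

The open set $\{y_2\ne0\}$ is a product neighbourhood $W_P\times\mathbb C^2$ of $W_P$. Van Kampen's theorem and excision therefore give
$$\pi_1V_P=\pi_1Y_P=\pi_1U(2),\qquad H_*(Y_P,V_P)=H_{*-4}(W_P). \tag{9}$$
The same statements hold over each $s\in P$. The homology formula also holds after pulling back to the universal cover of $U(2)$.

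The inclusions $Y_s\to Y_P$ and $W_s\to W_P$ are homotopy equivalences. By the five lemma, $V_s\to V_P$ is a homology equivalence on universal covers, and hence a weak equivalence. So Lemma 4.4 applies.

For $J_0$, unitary invariance splits off the factor $U(2)$. The remaining factor is $V'=Y'\setminus W'$, with $Y'\simeq S^3$ and $W'\simeq S^1$. As in (9), $V'$ is simply connected, and its only nonzero reduced homology groups are
$$H_3=\mathbb Z^2,\qquad H_4=\mathbb Z.$$
The Hurewicz map of a 2-connected space is onto in degrees three and four. Whitehead's theorem now gives $V'\simeq S^3\vee S^3\vee S^4$. ∎

## 7. Proof of Theorem C

The hypotheses and the value of $k$ hold for all large members of a polygonal exhaustion of $X$. The derivative map commutes with the inclusions. So we may assume that $X$ is polygonal, with $(1,1)$ among its normals.

Then $M$ is a blow-up of $\mathbb{CP}^2$ at infinity, and every $J\in\mathcal J$ descends to $\mathbb{CP}^2$. A curve $C\not\subset D$ of genus $\gamma$ has plane degree
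$$e=\sum_i\max(n_{i1},n_{i2})\,D_i\cdot C\ge1.$$
We have
$$\omega(C)\ge re,\qquad c_1(C)\le3e,\qquad \gamma=0\ \text{ if }e\le2.$$
The first inequality follows from (1), since $(r,0),(0,r)\in\Omega$. The second is the blow-up formula for $c_1$. The last statement is adjunction in $\mathbb{CP}^2$.

Choose an enlargement with $r/a'>\max(k,10/3)$ and $a'b'<[\omega]^2$.

**Claim.** *If $v'(C)>\omega(C)$, then $\widetilde C\subset\widetilde M(a',b')$ has Fredholm index at most $-(2k-2)$.*

By (3), $\alpha$ lies in the forward cone and $\alpha\cdot\widetilde C<0$. Since $\widetilde C\cdot\varpi^*[\omega]>0$ and $b^+=1$, this forces $\widetilde C^2\le-1$.

Let $m_j$ be the multiplicities of $C$ at the centres of the blow-ups. A generic member of the pencil has multiplicity at most $p$ at each centre, so $v'(C)\le a'\sum m_j$. Hence the integer $m=-c_1(\widetilde C)$ satisfies
$$m=\sum m_j-c_1(C)>(r/a'-3)\,e .$$
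The index is $2\gamma-2-2m$. There are two cases.

* If $e\le2$, then $\gamma=0$ and $m\ge k-2$, which gives the claim.
* If $e\ge3$, adjunction gives $2\gamma-2\le m-1$, so the index is at most $-m-1$. For $k\ge4$ we have $m\ge3k-8\ge2k-4$. For $k=3$ we have $m>e/3\ge1$, so again $m\ge2k-4$. The index is thus at most $-(2k-3)$. It is even, so the claim follows.

Now take a smooth family $(D^n,\partial D^n)\to(\mathcal J\times G,\mathcal U)$ with $n\le2k-3$. The blow-ups form a smooth family over $D^n$. Perturb the structures $J_s$ generically in a fixed spherical shell in $X$ around $0$.

Every curve through $0$ crosses this shell, because it must meet $D$. Parametric transversality therefore applies to its strict transform and shows that its index is at least $-n$. By the claim, all curves of the perturbed family satisfy $\omega(C)\ge v'(C)$. So the perturbed family lies in $\mathcal U$. Since $\mathcal U$ is open, the boundary stays in $\mathcal U$ throughout a small perturbation.

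Thus $\mathcal U\to\mathcal J\times G\simeq U(2)$ is $(2k-3)$-connected. Theorem D completes the proof. ∎
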